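# Two clocks and two parameters: the decidability frontier for parametric timed automata

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1993 Alur, Henzinger and Vardi asked whether reachability is decidable for timed automata with two parametric clocks. We prove that it is undecidable, already with two clocks in total and two parameters. We also prove that it is decidable with two clocks and one rational or real parameter. Together with earlier work, this determines decidability for every number of clocks and parameters.

## 1. Introduction

A *parametric timed automaton* (PTA) has finitely many locations, clocks and parameters. Clocks start at 0 and grow at rate 1. Each edge has a guard and resets some clocks to 0. A guard is a conjunction of comparisons $x\bowtie e$, where $x$ is a clock, $\bowtie\in\{<,\le,=,\ge,>\}$, and $e$ is a natural number or a parameter. A clock is *parametric* if it is compared with a parameter.

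The *reachability problem* asks whether the final location is reachable for some values of the parameters. Parameters range over $\mathbb N$, $\mathbb Q_{\ge0}$ or $\mathbb R_{\ge0}$. Delays are real (*dense time*). With integer parameters one also considers integer delays (*discrete time*).

### Previous results

For integer parameters, the following was known.

- Reachability is decidable with one parametric clock, in discrete time [2] and in dense time [5].
- It is undecidable with three clocks [2], even with one parameter and in either time domain [5].
- With two parametric clocks and **one** parameter, it is decidable in discrete time (Bundala and Ouaknine [8]) and EXPSPACE-complete (Göller and Hilaire [11]).

Both decidability results allow any number of nonparametric clocks. The case of two parametric clocks and several parameters has been open since [2]; see [3, 8, 11].

For rational parameters, Miller [16] proved decidability with one clock. He proved undecidability with one parameter and either three clocks, or one parametric and three nonparametric clocks. For two clocks and one real parameter, decidability was known for the subclass in which no edge tests and resets the same clock [6].

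### New results

**Theorem 1.**

(a) *Reachability is undecidable for PTA with two clocks and two parameters. This holds for integer parameters in discrete or dense time, and for rational or real parameters.*

(b) *For rational or real parameters, it remains undecidable when only one of the two clocks is parametric and both parameters lie in $[0,1]$.*

**Theorem 2.** *Reachability is decidable for PTA with two clocks and one rational or real parameter.*

**Corollary 3.** *Let $c,k\ge1$. In each of these settings, reachability for PTA with $c$ clocks and $k$ parameters is decidable if and only if $c=1$ or $(c,k)=(2,1)$. For integer parameters, the same holds when $c$ counts only parametric clocks.*

### Method and credit

Theorem 2 and Lemma 10 draw on the method that Clemente and Lasota [9] use for timed pushdown automata without parameters. They describe a clock by the fractional part of its last reset time, which delays do not change. Integer parts are recovered from *ticks*, the moments when a fractional part wraps around. The order-definable relations between fractional parts, their version of the clock difference relations of [14], are finitely many and closed under composition.

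Theorem 2 applies this separation once for each step of Euclid's algorithm. Theorem 1 has a programming model that resembles it. With one parameter as the time unit, our automaton stores a single fractional reset time and observes only ticks. Using a clock difference as a counter goes back to [2, 12, 8].

The main ingredient for Theorem 1 is that one counter can estimate the norm of a cubic algebraic integer. The graph we use is a discrete version of Dynnikov's systems of isometries, and Lemma 4(iii) is a step of their Rauzy induction (see [4]).

Gambhir's recent undecidability proof for word equations with length constraints [10] has a related step. It too tests a vector together with its images under matrices that commute with a renormalisation matrix. Its tests are word equations, whereas ours are walks of a counter. Deriving multiplication from divisibility and a predicate of power growth is an idea of Kosovskii [13].

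The proofs of Theorems 1 and 2 use three external results:

- solvability of polynomial equations in positive integers is undecidable [15];
- reachability in ordinary timed automata is decidable [1];
- a set of numbers definable in weak monadic second-order logic over $(\mathbb N,<)$ is effectively ultimately periodic [7].

## 2. A graph that measures a cubic norm

Let $a,b,c$ be positive integers and let $s=a+b+c$. The undirected graph $G(a,b,c)$ has vertices $0,1,\dots,2s$. Two vertices are adjacent if they differ by
$$2(a+b),\qquad 2(b+c)\qquad\text{or}\qquad 2(a+c).$$
Call the vertices $a,b,c,s$ *marked*. For each marked vertex, take the least vertex of its connected component. Let $h(a,b,c)$ be the largest of these four numbers.

**Lemma 4.**

(i) $h(a,b,c)\le s$.

(ii) *If each of $a,b,c$ is less than the sum of the other two, then $h(a,b,c)=s$.*

(iii) $h(a+b+c,a,b)=h(a,b,c)$.

*Proof.* Part (i) is clear. In (ii) all three step lengths exceed $s$, so the vertex $s$ is isolated.

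For (iii), put $P=2(a+b)$, $d_1=2(b+c)$ and $d_2=2(a+c)$. Let $G=G(a,b,c)$ and $G'=G(s,a,b)$. Then $G'$ has vertices $0,\dots,2s+P$ and step lengths $P$, $P+d_1$, $P+d_2$.

An edge of $G$ of length $P$ is an edge of $G'$. An edge $\{z,z+d_i\}$ of $G$ gives the path $z,\ z+d_i+P,\ z+d_i$ in $G'$.

Conversely, define $\pi(z)=z$ for $z\le2s$ and $\pi(z)=z-P$ otherwise. Since $P\le 2s$, this maps the vertices of $G'$ to those of $G$. Every edge of $G'$ has the form $\{z,z+d+P\}$ with $d\in\{0,d_1,d_2\}$ and $z+d\le2s$. Both $\pi(z)=z$ and $\pi(z+d+P)$ are equal or adjacent in $G$ to $z+d$.

Hence two vertices of $G$ are connected in $G$ exactly when they are connected in $G'$. In particular, the component of a vertex of $G$ has the same least vertex in both graphs. The marked vertices of $G'$ are $s,a,b$ and $c+P$, and the last is adjacent to $c$. ∎

Let $\tau\in(1.8,1.85)$ be the real root of the irreducible polynomial $t^3-t^2-t-1$. Let $\tilde\tau$ be one of its two nonreal roots. Write $\xi\mapsto\tilde\xi$ for the corresponding embedding of $\mathcal O=\mathbb Z[\tau]$ in $\mathbb C$. The norm
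$$N(\xi)=\xi\,|\tilde\xi|^2$$
is multiplicative, and $N(\tau)=1$. Thus $|\tilde\tau|=\tau^{-1/2}<3/4$.

Identify $(a,b,c)\in\mathbb Z^3$ with $a\tau+b(\tau^2-\tau)+c\in\mathcal O$. In these coordinates,
$$\tau\cdot(a,b,c)=(a+b+c,\ a,\ b).$$
Let $\mathcal O^+$ be the set of elements with three positive coordinates. Lemma 4(iii) says that $h(\tau\xi)=h(\xi)$ on $\mathcal O^+$.

We need four elementary facts.

**(F1)** If all coordinates of $\xi$ have absolute value at most $m$, then $|\xi|\le(\tau^2+1)m\le5m$.

**(F2)** If $\xi\in\mathcal O^+$, then $|\tilde\xi|\le\xi$. Indeed, $|\tilde\tau|<\tau$ and $|\tilde\tau^2-\tilde\tau|<21/16<\tau^2-\tau$.

**(F3)** The real-linear extension $\mathbb R^3\to\mathbb C$ of $\xi\mapsto\tilde\xi$ has kernel $\mathbb R\,(\tau^2,\tau,1)$. Indeed, this map is onto, and it turns $(a,b,c)\mapsto(a+b+c,a,b)$ into multiplication by $\tilde\tau$. It therefore kills the eigenvector $(\tau^2,\tau,1)$, whose eigenvalue is $\tau\neq\tilde\tau$.

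**(F4)** There is an integer $\kappa\ge1$ such that every coordinate of every $\xi$ has absolute value at most $\kappa\max(|\xi|,|\tilde\xi|)$. This is the equivalence of norms on $\mathbb R^3$.

By (F4), the set
$$\Lambda=\{\lambda\in\mathcal O:\ |\lambda|\le300\kappa,\ |\tilde\lambda|\le300\kappa\}$$
is finite. It contains 1. For $\xi\in\mathcal O^+$ define
$$H(\xi)=\max\{h(\lambda\xi):\ \lambda\in\Lambda,\ \lambda\xi\in\mathcal O^+\}.$$

**Proposition 5.** *There is an absolute constant $C$ such that, for all $\xi\in\mathcal O^+$,*
$$N(\xi)\le H(\xi)^3\le C\,N(\xi).$$

*Proof. Upper bound.* Since $\Lambda$ is finite and $N$ is multiplicative, it suffices to show that $h(\xi)^3=O(N(\xi))$ on $\mathcal O^+$.

Let $\xi=(a,b,c)$. If $a>b+c$, then $\xi/\tau=(b,c,a-b-c)$ lies in $\mathcal O^+$. It has a smaller coordinate sum and the same values of $h$ and $N$. So we may assume $a\le b+c$.

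Consider the cubic form $N$ on the compact set
$$\{(a,b,c)\in\mathbb R_{\ge0}^3:\ a+b+c=1,\ a\le b+c\}.$$
It is positive there by (F3), because $\tau^2>\tau+1$. Let $\varepsilon>0$ be its minimum. By homogeneity and Lemma 4(i),
$$N(\xi)\ge\varepsilon(a+b+c)^3\ge\varepsilon\,h(\xi)^3.$$

*Lower bound.* By (F2), the ratio $|\tilde\xi|/\xi$ lies in $(0,1]$. Dividing $\xi$ by $\tau$ multiplies this ratio by $\tau^{3/2}\in(1,3)$. So for some $n\ge0$, the element $\eta=\tau^{-n}\xi\in\mathcal O$ satisfies
$$\eta/3<|\tilde\eta|\le\eta.$$
In particular, $N(\xi)=N(\eta)\le\eta^3$. Let $m$ be the largest absolute value of a coordinate of $\eta$. Then $\eta\le5m$ and $m\le\kappa\eta$.

In the field $\mathbb Q(\tau)$, write
$$(14m,14m,14m)/\eta=t_0+t_1\tau+t_2\tau^2,\qquad t_i\in\mathbb Q.$$
Round each $t_i$ to a nearest integer, and call the resulting element $\lambda\in\mathcal O$. The coordinates of $\eta$, $\tau\eta$, $\tau^2\eta$ are bounded in absolute value by $m$, $3m$, $5m$ respectively. So every coordinate of $\lambda\eta$ lies in $[9.5m,\,18.5m]$.

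Thus $\lambda\eta\in\mathcal O^+$, and Lemma 4(ii) gives $h(\lambda\eta)\ge28.5m>\eta$. By (F1) and (F2),
$$|\tilde\lambda\tilde\eta|\le\lambda\eta\le100m\le100\kappa\eta,$$
so $\lambda\in\Lambda$. Finally, $\lambda\xi=\tau^n\lambda\eta\in\mathcal O^+$. Therefore
$$H(\xi)\ge h(\lambda\xi)=h(\lambda\eta)>\eta\ge N(\xi)^{1/3}.\qquad∎$$

## 3. One counter defines multiplication

A *sign machine* is a nondeterministic finite automaton with one counter $z\in\mathbb Z$, initially 0, and positive integer parameters $r_1,\dots,r_n$. Put $r_0=1$. A transition adds some $r_i$, subtracts some $r_i$, tests $z\ge0$, or tests $z<0$.

The machine *accepts* a valuation of its parameters if it can reach its final state. A relation on positive integers is *definable* if it is a projection of the set of valuations accepted by a sign machine.

**Proposition 6.** *Multiplication is definable. It is undecidable whether a sign machine accepts some valuation.*

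*Proof.* Let $e$ be an affine form in the parameters with integer coefficients. A machine can compare $z$ with $e$ without changing $z$: it subtracts $e$ or $e+1$, tests the sign, and adds the amount back. It can set $z$ to $e$ by adding $\pm1$ repeatedly and then testing $z=e$.

It follows that definable relations include affine equations and inequalities. They are effectively closed under disjunction, existential quantification and conjunction. For a conjunction, run two machines in sequence and reset the counter in between.

The following relations are also definable.

- *Divisibility $e\mid e'$.* Start at 0, add $\pm e$ repeatedly, and test $z=e'$.
- *The relation $h(a,b,c)\le d$.* For each of the four marked vertices in turn, set $z$ to that vertex and walk in $G(a,b,c)$. Check $0\le z\le2(a+b+c)$ after each step, and finish with the test $z\le d$.
- *The relation $H(\xi)\le d$.* For each of the finitely many $\lambda\in\Lambda$, the coordinates of $\lambda\xi$ are fixed integer linear forms in those of $\xi$. Check that one of them is nonpositive, or that all are positive and $h(\lambda\xi)\le d$.

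Fix an integer $X_0>\max(48,80C)$. We claim that, for $X\ge X_0$ and $Y\ge 1$, we have $Y=X^2$ if and only if there are $b,c\ge1$ such that $\xi=(Y,b,c)$ satisfies
$$H(\xi)\le X,\qquad H(\xi+1)\le X,\qquad X+i\mid Y-i^2\quad(i=0,1,2,3).\tag{1}$$

Suppose (1) holds. One of $\tilde\xi$ and $\tilde\xi+1$ has modulus at least $1/2$, and $\xi+1>\xi>Y$. Proposition 5 gives
$$Y/4\le\max\big(N(\xi),N(\xi+1)\big)\le X^3.$$
Hence $|Y-X^2|\le4X^3$.

Since $X^2\equiv i^2\pmod{X+i}$, the number $Y-X^2$ is divisible by $\operatorname{lcm}(X,\dots,X+3)$. This lcm is at least the product of the four numbers divided by the product of their pairwise gcds. So it is at least $X^4/12>4X^3$. Therefore $Y=X^2$.

Conversely, let $Y=X^2$. The divisibilities hold. Take $b=\lfloor Y/\tau\rfloor$ and $c=\lfloor Y/\tau^2\rfloor$. By (F3), $|\tilde\xi|<21/16+1<3$, so $|\tilde\xi+1|<4$. By (F1), $\xi+1\le5Y$. Both norms are thus at most $80X^2$. By Proposition 5, both values of $H^3$ are at most $80CX^2\le X^3$. This proves the claim.

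Now $v=u^2$ if and only if $v+2X_0u+X_0^2=(u+X_0)^2$, so squaring is definable. The identity $2uv=(u+v)^2-u^2-v^2$ gives multiplication.

From a polynomial equation we can therefore construct a sign machine that accepts some valuation exactly when the equation has a solution in positive integers. ∎

## 4. Two clocks and two parameters

We first replace sign tests by ticks. We then encode all the parameters in two.

A *carry machine* is a nondeterministic finite automaton with a *modulus* $Q$ and *steps* $r_0=1,r_1,\dots,r_n$. A valuation gives these integer values with $0\le r_i<Q$ for all $i$. The machine has a register $z\in[0,Q)$, initially 0. Its moves are
$$[r_i]_\epsilon:\quad z\mapsto z+r_i-\epsilon Q\qquad(\epsilon\in\{0,1\}).$$
A move is enabled exactly when its result lies in $[0,Q)$. We describe subroutines by regular expressions over moves.

**Lemma 7.** *From a sign machine $S$ one can construct a carry machine $M$ with the following properties. If $S$ accepts no valuation, neither does $M$. If $S$ accepts some valuation, then $M$ accepts a valuation with modulus $Q$ for every sufficiently large $Q$.*

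*Proof.* Give $M$ the steps $r_0,\dots,r_n$ of $S$ and new steps $\bar r_0,\dots,\bar r_n$. Let $Z=[\bar r_0]_0[1]_1$.

From $z=0$, the word $Z$ is executable exactly when $\bar r_0=Q-1$. In that case $Z$ is a zero test: it is executable only from 0, and it returns to 0.

The machine begins with $Z$, followed by $[r_i]_0[\bar r_i]_1Z$ for $i=1,\dots,n$. This prefix is executable exactly when $r_i+\bar r_i=Q$ for all $i$. In particular, it forces $r_i\ge1$.

Then $M$ represents a counter value in $[-Q,Q)$ as $kQ+z$, keeping $k\in\{-1,0\}$ in its state.

- To add $r_i$, it performs $[r_i]_\epsilon$ for some $\epsilon$ and replaces $k$ by $k+\epsilon$.
- To subtract $r_i$, it performs $[\bar r_i]_\epsilon$ for some $\epsilon$ and replaces $k$ by $k+\epsilon-1$.
- To test the sign, it inspects $k$.

Transitions that take $k$ outside $\{-1,0\}$ are omitted. This simulates exactly the runs of $S$ that stay in $[-Q,Q)$. Any finite run does so for large $Q$. ∎

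**Lemma 8.** *It is undecidable whether a carry machine with modulus $p$ and only the two steps $1,q$ accepts some valuation.*

*Proof.* Take $M$ from Lemma 7, and rename its steps $r_0=1,r_1,\dots,r_n$. We build a machine $M'$ with modulus $p$ and steps $1,q$. The number $q$ will serve as the modulus of $M$. The number $p$ will encode the steps of $M$, as in Gödel's $\beta$-function.

For $0\le i\le n$, put
$$m_i=1+(i+2)q,\qquad \rho_i=(-p)\bmod m_i\in[0,m_i).$$
Define
$$B_i=[1]_0\,[q]_0^{\,i+2},\qquad W_{i,\epsilon}=B_i^*\,[1]_0\,[q]_0^{\,i+1-\epsilon}\,[q]_1 .$$
An execution of $W_{i,\epsilon}$ with $k$ copies of $B_i$ changes the register by $(k+1)m_i-\epsilon q-p$. Its last move is $[q]_1$. So if it leads from $z$ to $z'$, then
$$0\le z'<q,\qquad z'\equiv z+\rho_i-\epsilon q\pmod{m_i}.\tag{2}$$

*Claim. Suppose $\rho_i<q$ and $0\le z<q$. Then $W_{i,\epsilon}$ can lead from $z$ to $z'$ if and only if $z'=z+\rho_i-\epsilon q\in[0,q)$.*

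For necessity, the two sides of the congruence in (2) differ by less than $2q<m_i$, so they are equal. For sufficiency, choose $k\ge0$ with $p+\rho_i=(k+1)m_i$. Before the last move the register only increases, and it reaches $z'+p-q<p$. So every move is enabled. This proves the claim.

The machine $M'$ begins with two checks, each of which starts and ends at $z=0$.

1. For each $i$, it executes $W_{i,0}$ and returns to 0 by $[1]_0^*[1]_1$. By (2) and the claim, this is possible exactly when $\rho_i<q$.
2. It executes $B_0^*[q]_0^4[1]_1$. Since $4q+1=2m_0-1$, this is possible exactly when $p+1$ is a multiple of $m_0$ and is at least $2m_0$. This forces $\rho_0=1$.

After these checks, $Q=q$ and $r_i=\rho_i$ form a valuation of $M$. Now $M'$ runs $M$, with each move $[r_i]_\epsilon$ replaced by $W_{i,\epsilon}$. By the claim, the simulation is exact. So if $M'$ accepts a valuation, then so does $M$.

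Conversely, suppose $M$ accepts a valuation. By Lemma 7 we may take its modulus $Q$ to be a multiple of $n!$. Put $q=Q$.

The numbers $m_i$ are then pairwise coprime. Indeed, a prime dividing $m_i$ and $m_j$, with $i<j$, divides $(j-i)q$ and hence $q$, although $m_i\equiv1\pmod q$. By the Chinese remainder theorem, there is $p\ge2m_0$ with $p\equiv-r_i\pmod{m_i}$ for all $i$. Both checks succeed, and $M'$ accepts $(p,q)$. Proposition 6 completes the proof. ∎

### Proof of Theorem 1

We simulate the machine of Lemma 8 with clocks $x,y$ and parameters $p,q$. After each simulated move, $x=z$ and $y=0$. Write edges as (guard; reset). For $s\in\{1,q\}$, use the following edges.

| Move | Edges |
|---|---|
| $[s]_0$ | $(y=s\wedge x<p;\ y:=0)$ |
| $[s]_1$ | $(x=p;\ x:=0)$, then $(y=s\wedge x<p;\ y:=0)$ |

Each row takes exactly $s$ time units. The first is executable exactly when $z+s<p$, and it leaves $x=z+s$. The second is executable exactly when $z+s\ge p$, and it leaves $x=z+s-p$.

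Let $U$ be the edge $(y=1;\ y:=0)$, and let $E$ be the edge $(x=p\wedge y=0;\ x:=0)$. Precede the simulation by
$$U\,U\,U^*\,E\ \ (y=q;\ y:=0)\ U\,U^*\,E.$$
This prefix is executable exactly when $p$ is an integer $\ge2$ and $p-q$ is a positive integer. It ends with $x=y=0$. Thus, whatever the parameter domain, only valuations of the carry machine pass. All delays are then integers. This proves (a).

For (b), change the guards as follows. Replace $1$ by a parameter $e$, replace $q$ by a parameter $f$, and replace $p$ by the constant 1. The clock $x$ is now nonparametric, and the prefix forces $e>0$. Rescaling time matches accepting runs for $(p,q)$ with accepting runs for $(e,f)=(1/p,q/p)$, in both directions. All successful values of $e,f$ are rational and lie in $[0,1]$. ∎

## 5. Two clocks and one real parameter

The *order type* of a tuple of reals records which of $<,=,>$ holds between each two entries. Our tuples always contain the entry 0. Write $\{u\}$ for the fractional part of $u$.

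We use the following *extension property*, which is quantifier elimination for $([0,1),<,0)$; compare [9]. If two tuples in $[0,1)$ have the same order type, then any extension of one by a further point can be matched by an extension of the other.

### 5.1 Strip systems

A *strip system of rank $m$* consists of the following data:

- a finite set of states, with designated states $\mathrm{in},\mathrm{out},s_1,\dots,s_m,t_1,\dots,t_m$, not necessarily distinct;
- for each pair of states $s,s'$, a formula $\varphi_{s,s'}(u,u')$. It is a Boolean combination of comparisons of $u'-u$ with $-1,0,1$, and of $u$ or $u'$ with $0,1,\alpha$.

For a real $\alpha\ge1$, the configurations are the pairs $(s,u)$ with $0\le u<\alpha+1$. There is an *internal edge* $(s,u)\to(s',u')$ when $\varphi_{s,s'}(u,u')$ holds. There are also two-way *seam edges*
$$(s_j,u)\leftrightarrow(t_j,u+\alpha)\qquad(0\le u<1,\ 1\le j\le m).$$
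The system *accepts* $\alpha$ if $(\mathrm{in},0)$ reaches $(\mathrm{out},0)$.

**Lemma 9.** *It is decidable whether a strip system $\mathcal S$ accepts some rational $\alpha\ge1$.*

*Proof.* Write $\alpha=n+\theta$, with $n\ge1$ an integer and $\theta\in[0,1)$.

**Step 1: finite summaries.** Let $\Pi=\{\mathrm{in},\mathrm{out}\}\cup\{j^-,j^+:1\le j\le m\}$. For $\pi\in\Pi$ and $f\in[0,1)$, define the configuration $\langle\pi,f\rangle$ by
$$\langle\mathrm{in},f\rangle=(\mathrm{in},f),\quad \langle\mathrm{out},f\rangle=(\mathrm{out},f),\quad \langle j^-,f\rangle=(s_j,f),\quad \langle j^+,f\rangle=(t_j,u).$$
Here $u$ is the point of $[\alpha,\alpha+1)$ with fractional part $f$. Its integer part is $n$ if $f\ge\theta$, and $n+1$ otherwise.

We claim that whether $\langle\pi,f_0\rangle$ reaches $\langle\pi',f\rangle$ by internal edges depends only on $\pi,\pi',n$ and the order type $o$ of $(0,\theta,f_0,f)$. Moreover, for fixed $\pi,\pi',o$, the set of such $n$ is effectively ultimately periodic.

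To see this, split register values into integer and fractional parts, $u=i+f$ and $u'=i'+f'$. Reals compare lexicographically by these parts. So once the order type of $(0,\theta,f,f')$ is fixed, the existence of an internal edge is a first-order condition on $n,i,i'$ over $(\mathbb N,<)$. This includes the range conditions on $u$ and $u'$.

Form an abstract graph with vertices $(s,i,o)$, where $i\le n+1$ and $o$ is an order type of $(0,\theta,f_0,f)$. Put an edge $(s,i,o)\to(s',i',o')$ if some order type of $(0,\theta,f_0,f,f')$

- restricts to $o$ on $(0,\theta,f_0,f)$,
- restricts to $o'$ on $(0,\theta,f_0,f')$, and
- satisfies the edge condition.

Internal paths from $\langle\pi,f_0\rangle$ project to abstract paths whose first vertex satisfies $f=f_0$. Conversely, take such an abstract path and any concrete realisation of its last vertex. By the extension property, the path lifts backwards edge by edge, with $\theta$ and $f_0$ fixed. The lift starts at fractional part $f_0$.

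Reachability in the abstract graph is expressible in weak monadic second-order logic over $(\mathbb N,<)$, using one set variable for each pair $(s,o)$. The claim follows from [7].

Let the *summary* $\Sigma(\mathcal S,n)$ be the set of triples $(\pi,\pi',o)$ for which an internal path exists. For rank $m$ there are only finitely many possible summaries, however many states the system has.

**Step 2: one step of Euclid's algorithm.** For a summary $\Sigma$ and $\theta\in[0,1)$, define a graph $R(\Sigma,\theta)$ on $\Pi\times[0,1)$. It has an edge $(\pi,f)\to(\pi',f')$ when $(\pi,\pi',o)\in\Sigma$, where $o$ is the order type of $(0,\theta,f,f')$. It also has two-way edges
$$(j^-,f)\leftrightarrow(j^+,\{f+\theta\}).$$
Call $(\Sigma,\theta)$ *good* if $(\mathrm{in},0)$ reaches $(\mathrm{out},0)$ in this graph. Cutting paths at seam edges shows that
$$\mathcal S\text{ accepts }n+\theta\iff(\Sigma(\mathcal S,n),\theta)\text{ is good}.\tag{3}$$

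If $\theta=0$, all edges of $R(\Sigma,0)$ are defined by the order type of $(0,f,f')$. By the extension property, goodness is then decided in the finite graph that records only $\pi$ and whether $f=0$.

To handle $\theta>0$, define a strip system $\mathcal S_\Sigma$ of the **same rank** $m$. Its states are $\Pi$, and its seams are given by $s_j=t_j=j^+$. Its internal edges are:

- $(\pi,u)\to(\pi',u')$ when $u,u'<\alpha$ and $(\pi,\pi',o)\in\Sigma$, where $o$ is the order type of $(0,1,u,u')$;
- $(j^-,u)\leftrightarrow(j^+,u+1)$ when $u<\alpha$.

This system does not depend on $\theta$. Evaluate it at $\alpha=1/\theta$. Each configuration with $u\ge\alpha$ is either isolated or joined by a seam to $(j^+,u-\alpha)$. Discard the former, contract the seams, and put $f=\theta u$. The result is $R(\Sigma,\theta)$. Thus, for $\theta>0$,
$$(\Sigma,\theta)\text{ is good}\iff\mathcal S_\Sigma\text{ accepts }1/\theta.\tag{4}$$

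**Step 3: reading continued fractions.** The rationals $\alpha\ge1$ are exactly the continued fractions $[n_0;n_1,\dots,n_k]$ with all $n_i\ge1$, and with $n_k\ge2$ if $k\ge1$. Put
$$\Sigma_0=\Sigma(\mathcal S,n_0),\qquad \Sigma_i=\Sigma(\mathcal S_{\Sigma_{i-1}},n_i).$$
By (3) and (4), $\mathcal S$ accepts $\alpha$ exactly when $(\Sigma_k,0)$ is good.

So acceptance is recognised by a finite automaton on summaries that reads $n_0,\dots,n_k$. By Step 1, its transitions are labelled by computable ultimately periodic sets. Whether it accepts a sequence of the stated form is a finite graph search. ∎

### 5.2 Proof of Theorem 2

A fixed sequence of edges imposes a finite system of rational linear inequalities on the parameters and delays. Such a system has a real solution only if it has a rational one. So it suffices to consider a rational parameter $p$. We reduce the problem to finitely many instances of Lemma 9.

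**Thresholds.** Let $K\ge1$ be an integer bounding the constants of the PTA. The values $p\in\{0,\dots,K\}$ are handled by [1]. Treat each remaining interval separately, choosing lengths $a,b$ and a finite set of *thresholds* as follows.

- For $p\in(k,k+1)$ with $k<K$, put $a=p-k$ and $b=1-a$. The thresholds are the points of $\mathbb N\cup(\mathbb N+a)$ up to $K+1$.
- For $p>K$, put $a=p-K$ and $b=1$. The thresholds are $0,1,\dots,K,p,p+1$.

In either case, $a/b$ ranges over all positive rationals. Consecutive thresholds differ by $a$ or $b$, in a fixed pattern.

Split into the cases $a\ge b$ and $b\ge a$. Rescale time so that the smaller length is 1 and the larger is $\alpha$. Now $\alpha$ ranges over all rationals $\ge1$. The thresholds $0=c_0<\dots<c_L$ have gaps $1$ or $\alpha$, and guards compare clocks with thresholds below $c_L$.

We may restrict to runs in which both clocks stay in $[0,c_L]$. To arrange this, reset a clock when it reaches $c_L$ and set a flag in the location. Evaluate guards on a flagged clock as if its value were $c_L$, and clear the flag at its next original reset. We may also assume that each edge resets at most one clock, by splitting a double reset with a zero guard.

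**One register.** A *cell* is a singleton $\{c_i\}$ or an open gap $(c_i,c_{i+1})$. An abstract configuration $(\ell,I,J,w)$ consists of a location, two cells and a real $w\in I-J$. It represents the nonempty set
$$\{(x,y)\in I\times J:\ x-y=w\}.$$
A guard is either true or false throughout $I\times J$. The abstract steps are as follows.

- A delay keeps $w$ and moves to cells $I'\ge I$ and $J'\ge J$ with $w\in I'-J'$.
- An enabled edge without a reset changes only the location.
- An enabled edge resetting $y$ also replaces $J$ by $\{0\}$, and $w$ by some $w'\in(w+J)\cap I$.
- An enabled edge resetting $x$ also replaces $I$ by $\{0\}$, and $w$ by some $w'\in(w-I)\cap(-J)$.

Concrete runs project to abstract runs. Conversely, *every* valuation represented by a reachable abstract configuration is reachable, by induction on the run. After a delay into a different pair of cells, every new point lies later on the same diagonal than every old point. An edge without a reset keeps the set. After a reset, the new set is a single point, the image of an old point. So the abstraction preserves reachability exactly.

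**Primitive operations.** Every cell, and the negative of every cell, is a translate of $\{0\}$, $(0,1)$ or $(0,\alpha)$ by some $i\alpha+j$ with fixed integers $i,j$. To compare $w$ with $i\alpha+j$, we can translate, test the sign and translate back. Hence the abstract steps can be built from these operations:

1. add $\pm\alpha$;
2. add $\pm1$, or add an arbitrary element of $(0,1)$;
3. strictly increase, or strictly decrease, $w$ without changing $\lfloor w/\alpha\rfloor$;
4. compare $w$ with 0.

Indeed, adding an element of $(0,\alpha)$ is either an increase of type 3, or the addition of $\alpha$ followed by a decrease of type 3. All intermediate values satisfy $|w|\le D\alpha$, for a computable $D$ independent of $\alpha\ge1$.

**The strip system.** Represent $w$ as $k\alpha+u$, with $0\le u<\alpha+1$ and with the bounded integer $k$ kept in the state. For each control state $t$ and each two consecutive values of $k$, introduce the seam
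$$((t,k+1),u)\leftrightarrow((t,k),u+\alpha)\qquad(0\le u<1).$$
Call a representation *normal* if $u<\alpha$. Since $\alpha\ge1$, any other representation is one seam edge away from the normal one.

Operation 1 changes only $k$. Operations 3 and 4 are internal edges between normal representations. Adding 1, or an element of $(0,1)$, is an internal edge from a normal representation. Subtracting 1 is an internal edge into a normal representation.

Let $\mathrm{in}$ be the initial state with $k=0$, and add edges from the accepting states to $(\mathrm{out},0)$. This strip system accepts exactly those $\alpha$ for which the PTA reaches its final location. Lemma 9 completes the proof. ∎

## 6. The classification

The decidability result of [8, 11] concerns discrete time. The same separation of integer and fractional parts transfers it to dense time; compare [5] for one parametric clock.

**Lemma 10.** *For integer parameters, dense-time reachability reduces to discrete-time reachability with the same parameters, the same parametric clocks and one extra nonparametric clock.*

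*Proof.* Let $t$ be the current time. Let $t_x$ be the last reset time of clock $x$, initially 0. The discrete automaton keeps $X=\lfloor t\rfloor-\lfloor t_x\rfloor$ in its copy of $x$. Its location stores the order type of $(0,\{t\},(\{t_x\})_x)$.

We have $x=X+\{t\}-\{t_x\}$. So comparing $x$ with an integer $e$ amounts to comparing $X$ with $e$, with ties broken by the stored order type.

A delay to time $t'$, followed by an edge, is simulated by the integer delay $d=\lfloor t'\rfloor-\lfloor t\rfloor$ and a guess of the position of $\{t'\}$ in the order type. The only constraint, $t'\ge t$, says that $d\ge1$ or $\{t'\}\ge\{t\}$. An extra clock, reset on every edge, detects whether $d=0$. Resetting $x$ sets $X=0$ and $\{t_x\}=\{t'\}$.

Dense runs give discrete runs by construction. Discrete runs lift to dense runs by the extension property. ∎

*Proof of Corollary 3.* Theorem 1 covers $c\ge2$ and $k\ge2$.

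For integer parameters, the case $c=1$ is decidable and the case $c\ge3$ is undecidable by [2, 5]. The case $(2,1)$ is decidable by [8, 11] and Lemma 10. These decidability results allow additional nonparametric clocks.

Rational and real parameters give the same problem, as noted in Section 5.2. For them, the cases $c=1$ and $c\ge3$ are due to Miller [16], and the case $(2,1)$ is Theorem 2. ∎

We do not determine the complexity of the problem in Theorem 2.
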